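# Unknotting number one is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a knot in $S^3$ has unknotting number one. We also prove the conjecture of Coward and Lackenby that a nontrivial knot has only finitely many unknotting crossing changes, and the algorithm finds all of them.

## 1. Introduction

A *crossing circle* for a knot $K\subset S^3$ is the boundary of a disc that meets $K$ transversely in two points of opposite sign. A *crossing change* is $\pm1$ surgery on a crossing circle. Two crossing changes are *equivalent* if their coefficients agree and their circles are isotopic in the complement of $K$. A nontrivial knot has *unknotting number one* if some crossing change unknots it.

**Previous results.** Ozsváth and Szabó [OS] obtained a strong obstruction to unknotting number one from Heegaard Floer homology. Together with work of Gordon and Luecke [GL2], it settled the question for knots with at most ten crossings. Greene [Gr] developed the method further, and McCoy [Mc] used it to solve the problem for alternating knots. Other solved classes include two-bridge knots [KaM], genus one knots [ST2, Ko] and large algebraic knots [GL2]. Other knots are still treated one at a time by obstructions; see for example [Lee].

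Lackenby gave algorithms for two neighbouring problems: unknotting by a generalised crossing change of order at least two [L2], and splitting certain links by one crossing change [L3]. Those results use surgery at distance at least two. Whether unknotting number one is decidable has remained open [CL, L3]. Coward and Lackenby conjectured that a knot has only finitely many unknotting crossing changes [CL, Conjecture 1.3], and proved this in genus one.

**New results.**

**Theorem A.** *There is an algorithm that, given a diagram of a knot in $S^3$, decides whether the knot has unknotting number one.*

**Theorem B.** *Every nontrivial knot has only finitely many unknotting crossing changes up to equivalence. There is an algorithm that lists them.*

**Theorem C.** *A hyperbolic knot has only finitely many crossing changes that lower its genus by at least two, up to equivalence. There is an algorithm that lists them.*

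The lists may contain repetitions. We make no claim about running time.

**Outline.** By Scharlemann and Thompson, an unknotting crossing change untwists a Hopf band in a minimal genus Seifert surface. The difficulty, pointed out in [CL], is that one surface can contain infinitely many Hopf bands.

A Hopf band is determined by an arc $\alpha$ and its image $\alpha'$ under a partially defined monodromy. Suppose untwisting lowers the genus by at least two. We show that $\alpha$ can then be long only if $\alpha$ and $\alpha'$ travel together for a long time from one of their common endpoints (§§3–4). An infinite family of such arcs would produce a lamination invariant under the partial monodromy. This leads to a computable bound on $\alpha$ (§5). Satellite knots and genus one knots are handled in §6.

## 2. Background

### 2.1. Sutured manifolds

The sutures $\Gamma$ of a sutured manifold are curves dividing the boundary into $R_+$ and $R_-$. We write $R=R_+\sqcup R_-$. A boundary torus may be *set aside*, in which case it belongs to neither. The sutured manifold is *taut* if it is irreducible and $R_\pm$ are incompressible and Thurston norm minimising.

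A *product disc* is a properly embedded disc that crosses $\Gamma$ twice. A *product annulus* has one boundary curve in each of $R_\pm$.

Decomposing along an oriented surface $\Sigma$ means cutting along it and adding its two copies to $R_+$ and $R_-$ respectively. As usual, no curve of $\partial\Sigma$ may bound a disc in $R$, and no component of $\Sigma$ may be a disc with boundary in $R$. If the result is taut, then $\Sigma$ is incompressible.

We use the following results of Gabai [G1, §§3–4], [G2, §§0–1]; see also [S2, §§3–5].

* **(G1)** A Seifert surface has minimal genus if and only if its complementary sutured manifold is taut. Decomposing along a product disc preserves both tautness and non-tautness.
* **(G2)** If a connected sutured manifold decomposes to a taut one, then it is taut or is a solid torus without sutures.
* **(G3)** Let $X$ be connected and taut, with nonempty sutures and one torus $T$ set aside. There is a sequence of decompositions $X=X_0\rightsquigarrow\cdots\rightsquigarrow X_n$ with every $X_i$ taut, such that:
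  * each decomposing surface misses $T$, and is a connected nonseparating surface, a product disc or a product annulus;
  * the component of $X_n$ containing $T$ has exactly one other boundary component, which is a torus.

Statement (G3) is the hierarchy relative to a torus used in the proofs of [G2, Theorem 1.8] and [S2, Theorem 5.1]. We do not assume atoroidality, so the final component need not be $T^2\times I$.

### 2.2. Hopf discs

Let $K$ have genus $g$ and exterior $M$. Let $S\subset M$ be a minimal genus Seifert surface, and let $N$ be $M$ cut along $S$. Then $\partial N$ consists of a top copy of $S$, a bottom copy of $S$, and an annulus $\partial S\times I$ with the suture at mid-height. We take product discs to meet this annulus in two vertical sides. So a product disc has a *top edge* $\alpha$ and a *bottom edge* $\alpha'$. These are arcs in $S$ with the same endpoints $x,y$.

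A product disc $\Pi$ is a *Hopf disc* if, after isotopy rel endpoints, $\alpha$ and $\alpha'$ have disjoint interiors and $\alpha'$ approaches $\alpha$ from opposite sides at $x$ and at $y$. These are the clean alternating product discs of [CL]. They correspond to Hopf plumbing summands of $S$ [CL, Theorem 2.3].

The core $\gamma$ of the Hopf band is $\alpha\cup\alpha'$, pushed into the interior of $S$. It can be made to cross $\alpha$ exactly once, and likewise $\alpha'$. The band is untwisted by a crossing change on the circle $c(\alpha)$ that runs along $\alpha$ just above $S$, around $K$, and back along $\alpha$ just below $S$.

**Theorem 2.1** (Scharlemann–Thompson [ST2, Proposition 3.1]; see also [Ko], [CL, Theorem 2.1], [Cow]). *Every crossing change that lowers the genus of a knot is equivalent to one that untwists a plumbed Hopf band in a minimal genus Seifert surface.*

Sliding the upper half of $c(\alpha)$ across $\Pi$ isotopes $c(\alpha)$ to $\gamma$ in $M$. The framing of $\gamma$ given by $S$ is some $\epsilon=\pm1$, and the surgery on $c(\alpha)$ that changes this framing to $0$ has coefficient $\epsilon$. So the crossing change is surgery on $\gamma$ with the framing given by $S$.

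After this surgery, $S$ compresses along $\gamma$ to a Seifert surface $\widehat S$ of genus $g-1$ for the new knot. The complementary sutured manifold of $\widehat S$ is $N[\gamma^+,\gamma^-]$, obtained by attaching 2-handles to $N$ along the top and bottom copies of $\gamma$.

Call $\Pi$ **deep** if its crossing change lowers the genus by at least two. By (G1),

$$\Pi\text{ deep}\quad\Longrightarrow\quad N[\gamma^+,\gamma^-]\text{ is not taut.}\tag{2.1}$$

### 2.3. Standard algorithms

We use the following consequences of normal surface theory; see [Mat, Chapters 4 and 6] and [JT].

* **(A1)** Knot genus is computable. Equivalence of knots and homeomorphism of knot exteriors are decidable.
* **(A2)** The JSJ decomposition of a knot exterior can be constructed and its Seifert pieces recognised. The characteristic $I$-bundle of the pair $(N,R)$ can also be constructed, for instance from the JSJ decomposition of the double of $N$ along $R$.
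* **(A3)** Consider a compact 3-manifold with torus boundary whose interior is hyperbolic of finite volume. Up to isotopy, it contains finitely many connected, orientable, incompressible and boundary-incompressible surfaces of given Euler characteristic. A finite list containing them can be constructed.

## 3. A criterion for taut handle addition

Let $(N',L)$ be a connected taut sutured manifold. Let $b\subset\partial N'$ be a simple closed curve that crosses $L$ at exactly two points $z_1,z_2$. Attach a 2-handle along $b$ to obtain $N'[b]$. Make it a sutured manifold by joining the two ends of $L$ across each end disc of the handle.

**Proposition 3.1.** *Assume that $N'[b]$ has connected boundary and embeds in $S^3$. Suppose $Q\subset N'$ is a disjoint union of product discs, with $\partial Q$ transverse to $b$, such that:*

1. *$\partial Q$ passes through $z_1$ and $z_2$, and the directions in which it enters $R_+$ at these two points lie on opposite sides of $b$;*
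2. *no subarc of $b$ between consecutive points of $b\cap\partial Q$ is homotopic in $N'$, rel endpoints, into $Q$.*

*Then $N'[b]$ is taut.*

The proof uses the *index* of a properly embedded, possibly nonorientable, surface $G$:
$$\operatorname{ind}(G)=|\partial G\cap\Gamma|-2\chi(G).$$
Steps 3 and 4 adapt Scharlemann's parameterizing surfaces [S2, §7] and Lackenby's use of them in [L1]. The new ingredient is the surface built in Step 2.

*Proof.* Suppose $N'[b]$ is not taut. Discard the components of $Q$ that miss $b$, and put $m=|b\cap\partial Q|\ge2$.

The components of $Q$ lift to disjoint separating discs in the universal cover of $N'$. If a lift of $b$, parametrised by $\mathbb R$, met one of these discs twice, it would meet some disc at two consecutive intersection points. This contradicts (2). Hence $b$ has infinite order in $\pi_1N'$, and

$$\text{each lift of }b\text{ meets each lifted disc at most once.}\tag{3.1}$$

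**Step 1: replace the handle addition by a Dehn filling.**

Let $A=(\mathbb R/\mathbb Z)\times J$ be a thin annular neighbourhood of $b$, where $J$ is an interval. Choose coordinates so that $\partial Q\cap A$ consists of the $m$ arcs $\{i/m\}\times J$. Regard $J$ as an arc in a second circle $\mathbb R/\mathbb Z$, and put
$$Z=(\mathbb R/\mathbb Z)_\theta\times(\mathbb R/\mathbb Z)_t\times[0,1]_r .$$
Form $X=N'\cup Z$ by identifying $A$ with $\{t\in J,\ r=1\}$. Let $A^*$ be the complementary annulus in $\{r=1\}$, and set aside the torus $T=\{r=0\}$. Let $\sigma\subset T$ be a $\theta$-circle with $t\notin J$.

Continue the sutures $L\smallsetminus A$ across $A^*$ by two spanning arcs, joining $R_+$ to $R_+$ and $R_-$ to $R_-$. Different choices are related by twisting along the annulus $\sigma\times[0,1]$.

The resulting sutured manifold is homeomorphic to $(N',L)$ with a parallel copy of $b$ drilled out. It is taut, because $N'$ is taut and $b$ is homotopically nontrivial.

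The Dehn filling $X(\sigma)$ is $N'[b]$ with a 1-handle attached. The annulus $\sigma\times[0,1]$ caps off to the cocore of this handle, which is a product disc. Thus $X(\sigma)$ embeds in $S^3$, and by (G1) it is not taut.

**Step 2: a surface of index $2m-2$.**

Number the arcs of $\partial Q\cap A$ cyclically so that arcs $0$ and $p$ pass through $z_1$ and $z_2$, and arcs $1,\dots,p-1$ lie in $R_+$. By (1), the arcs that end in $R_+$ are

* $0,\dots,p-1$ on one boundary circle of $A$;
* $1,\dots,p$ on the other.

Let $f\colon\mathbb R/\mathbb Z\to\mathbb R/\mathbb Z$ be a monotone map of degree $\pm1$ that vanishes on $J$. Define an annulus
$$P=\{(\theta,t,r)\in Z: m\theta=f(t)\}.$$
It meets $A$ in $\partial Q\cap A$. Choose the sign of the degree so that $P\cap A^*$ joins the end of arc $i$ on the first circle to the end of arc $i+1$ on the second. Each arc of $P\cap A^*$ then joins $R_+$ to $R_+$ or $R_-$ to $R_-$. We may therefore draw the sutures in $A^*$ disjoint from $P$.

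The surface $G_0=Q\cup P$ is connected and properly embedded in $X$. It may be nonorientable. It meets $T$ in one curve $\zeta$, which crosses $\sigma$ in $m$ points. The suture crossings at $z_1,z_2$ have disappeared, so
$$\chi(G_0)=\chi(Q)-m,\qquad |\partial G_0\cap\Gamma|=2\chi(Q)-2,\qquad \operatorname{ind}(G_0)=2m-2 .$$

Call a connected surface $G$ *good* if $G\cap T=\zeta$ and no path in $G$ joining two distinct points of $\zeta\cap\sigma$ is homotopic in $X$, rel endpoints, into $\sigma$. We claim that $G_0$ is good.

The annulus $A$ is $\pi_1$-injective in both $N'$ and $Z$. So its lifts cut the universal cover of $X$ into copies of the universal covers of $N'$ and $Z$, arranged in a tree. In each piece, a component of the preimage of $Q$ or $P$ meets a given lift of $A$ in at most one arc. For $Q$ this is (3.1), and for $P$ it follows from the defining formula.

Consider a path in the preimage of $G_0$ with both ends in one piece. If it leaves that piece, then somewhere it enters a piece and exits through the same lift of $A$. It does so through the same arc, so this excursion can be removed. Repeating, we obtain a path in the preimage of $G_0$ with the same endpoints that stays in one piece. In the universal cover of $Z$, each component of the preimage of $P$ meets each lift of $\sigma$ exactly once. This proves the claim.

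**Step 3: carry the surface through a hierarchy.**

Take a hierarchy $X_0\rightsquigarrow\cdots\rightsquigarrow X_n$ as in (G3). We show by induction that each $X_i$ contains a properly embedded good surface of index at most $2m-2$.

Consider the following moves on a good surface $G\subset X_i$. Each uses a disc with interior disjoint from $G$. After each move we keep only the component containing $\zeta$.

* (a) Cap off a boundary curve with a disc in $R$, and push the disc inside.
* (b) Surger along a disc whose boundary lies in $G$.
* (c) Surger along a disc whose boundary consists of an arc in $G$ and an arc in $R$.

These moves preserve goodness, since paths can be pushed off the new discs. They also do not increase the index. Move (a) lowers it by $2$. Move (b) lowers the total index by $4$, and a discarded component has index at least $-4$. Move (c) lowers the total index by $2$, and a discarded component has nonempty boundary, hence index at least $-2$.

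Let $\Sigma$ be the next decomposing surface. Among good surfaces of index at most $2m-2$ in general position with $\Sigma$, choose $G$ to minimise lexicographically the numbers of components
$$\big(|\partial G\cap\partial\Sigma|,\ |G\cap\Sigma|,\ |\partial G|\big).$$
Cut $G$ along $\Sigma$ to obtain $G'\subset X_{i+1}$. Each arc of $G\cap\Sigma$ raises $\chi$ by one and creates two suture crossings. Thus $\operatorname{ind}(G')=\operatorname{ind}(G)$.

Suppose a curve of $\partial G'$ bounds a disc $E$ in $R(X_{i+1})$. Take $E$ innermost. The seams along $\partial\Sigma$ divide $E$ into pieces lying in $R(X_i)$ and pieces lying in copies of $\Sigma$. No seam in $E$ is closed, since an innermost one would violate the conditions on a decomposing surface. There are two cases.

* If $E$ contains a seam, take an outermost piece. Either it is a bigon in $R(X_i)$, removable by an isotopy of $G$, or it lies in $\Sigma$ and gives a move (c).
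* If $E$ contains no seam, it gives a move (a) or (b).

Each case contradicts minimality.

Since $X_{i+1}$ is taut, no component of $G'$ is a disc with boundary in $R$. No component is closed. So every component not containing $\zeta$ has nonnegative index. The component containing $\zeta$ is therefore good and has index at most $2m-2$.

**Step 4: the end of the hierarchy.**

Let $Y$ be the component of $X_n$ containing $T$, with $\partial Y=T\cup T'$. By the form of the decomposing surfaces, every component of every $X_i$ meets both $R_+$ and $R_-$. In particular, $T'$ has sutures. They are essential, since $Y$ is taut, and so there are at least two.

The same surfaces decompose the filled manifolds $X_i(\sigma)$, and the exception in (G2) cannot occur. Since $X(\sigma)$ is not taut, neither is $Y(\sigma)$. Now $Y(\sigma)$ is a submanifold of $S^3$ bounded by a torus, so it is irreducible. Its regions $R_\pm$ are annuli, so they must be compressible. Hence the sutures bound discs in $Y(\sigma)$.

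The torus $T'$ is incompressible in $Y$, because $Y$ is irreducible and has another boundary component. It is therefore incompressible in $X$. A parallel copy of it in $Y$ separates $T$ from $\partial X\smallsetminus T$. Intersect this copy with $\sigma\times[0,1]$ and remove trivial curves. This gives an annulus in $Y$ from $\sigma$ to an essential curve of $T'$. That curve bounds a disc in $Y(\sigma)$, so it is parallel to the sutures.

Thus each suture $s\subset T'$ cobounds an annulus with $\sigma$. Let $G\subset Y$ be the good surface from Step 3, and make this annulus transverse to $G$. Each of the $m$ points of $\zeta\cap\sigma$ is an endpoint of an arc of intersection. By goodness, the other endpoint cannot lie on $\sigma$. Hence $|\partial G\cap s|\ge m$.

There are at least two sutures. Also $\chi(G)\le0$, since $G$ has boundary on both $T$ and $T'$. So $\operatorname{ind}(G)\ge2m$, a contradiction. ∎

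## 4. The two edges of a deep Hopf disc

Return to the notation of §2.2, and let $\Pi$ be a Hopf disc. Let $\mathcal D\subset N$ be a properly embedded surface, each of whose components is one of the following:

* a product disc;
* an incompressible torus;
* an incompressible annulus with boundary in the two copies of $S$, not parallel into either copy.

Let $d^+$ and $d^-$ be the intersections of $\mathcal D$ with the top and bottom of $N$, regarded as 1-manifolds in $S$. We assume that they miss $x$ and $y$.

Isotope $\Pi$, fixing its vertical sides, to minimise $|\Pi\cap\mathcal D|$. Irreducibility and incompressibility eliminate closed curves of intersection. An outermost arc with both ends on one edge of $\Pi$ is either removable or shows that an annulus of $\mathcal D$ is parallel into a copy of $S$. So $\Pi\cap\mathcal D$ consists of vertical arcs, running from top to bottom.

There is no bigon between $\alpha$ and $d^+$, or between $\alpha'$ and $d^-$, since pushing across one would merge two of these arcs. We call this *standard position*.

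Lift $\alpha$ and $\alpha'$ to arcs $\tilde\alpha,\tilde\alpha'$ in the universal cover $\tilde S$ with a common endpoint $\tilde x$ over $x$. An arc $e$ of $\Pi\cap\mathcal D$ determines two separating curves in $\tilde S$:

* the lift of a component of $d^+$ that crosses $\tilde\alpha$ at the top end of $e$;
* the lift of a component of $d^-$ that crosses $\tilde\alpha'$ at the bottom end of $e$.

Say that $e$ is *shared at $x$* if at least one of these curves separates $\tilde x$ from the far endpoints of both $\tilde\alpha$ and $\tilde\alpha'$. Define *shared at $y$* in the same way, using lifts with a common endpoint over $y$.

**Theorem 4.1.** *If $\Pi$ is deep and in standard position, then every arc of $\Pi\cap\mathcal D$ is shared at $x$ or at $y$.*

*Proof.* Suppose that $e$ is shared at neither. Discard the components of $\mathcal D$ that miss $\Pi$. Cut $N$ along $\Pi$ to obtain a connected taut sutured manifold $(N',L)$, with $L$ at mid-height. Its boundary contains two copies $\Pi_1,\Pi_2$ of $\Pi$. The surface $\mathcal D$ is cut into a union $Q$ of product discs. We construct a curve $b$ to which Proposition 3.1 applies.

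**The arcs $\beta^\pm$.** In the top copy of $S$, draw $\alpha'$ with interior disjoint from $\alpha$ and without bigons with $d^+$. After cutting along $\alpha$, move its endpoints slightly onto the two copies of $\alpha$. Call the resulting arc $\beta^+$. It is $\gamma^+$ cut open along $\Pi$. In the same way, draw $\alpha$ in the bottom copy of $S$, without bigons with $d^-$, to obtain an arc $\beta^-$. It is $\gamma^-$ cut open.

At a common endpoint, if $\alpha'$ lies on one side of $\alpha$, then $\alpha$ lies on the opposite side of $\alpha'$. Since $\Pi$ is a Hopf disc, we can therefore label its copies so that the endpoints lie as follows.

| | on $\Pi_1$ | on $\Pi_2$ |
|---|---|---|
| $\beta^+$ | near $x$ | near $y$ |
| $\beta^-$ | near $y$ | near $x$ |

A *half-bigon* is a triangle bounded by an end segment of $\beta^+$, a segment of a copy of $\alpha$, and a segment of $d^+$. Remove innermost half-bigons one at a time. Each removal slides an endpoint of $\beta^+$ past the top end of one vertical arc $e'$. It deletes one crossing of $\beta^+$ with $d^+$ and creates none.

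The deleted crossing is one of the original crossings of $\alpha'$ with $d^+$. So the lift of $d^+$ determined by $e'$ also crosses the adjacent lift of $\alpha'$, and does so exactly once. Hence $e'$ is shared, and $e'\neq e$.

Do the same at the bottom. The arcs $\beta^\pm$ now have no bigons or half-bigons with $d^\pm$, and no endpoint has passed $e$.

**The curve $b$.** In each $\Pi_i$, the copy of $e$ separates the endpoint of $\beta^+$ from the endpoint of $\beta^-$. Join these endpoints by a diagonal that is monotone in both coordinates and crosses $e$ at mid-height, at a point $z_i$. Let $b$ be the union of $\beta^+$, $\beta^-$ and the two diagonals. It crosses $L$ exactly at $z_1$ and $z_2$.

In $N[\gamma^+,\gamma^-]$, the union of a neighbourhood of $\Pi$ with the two 2-handles is a ball. This ball meets $N'$ in an annular neighbourhood of $b$. The rest of its boundary consists of two discs, each crossed by one arc of the suture. Therefore
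$$N'[b]=N[\gamma^+,\gamma^-]$$
as sutured manifolds. This manifold is the complement of a Seifert surface, so it embeds in $S^3$ and has connected boundary. By (2.1) it is not taut. It remains to check (1) and (2) of Proposition 3.1.

**Condition (1).** Let $s_i$ be the segment of the top edge of $\Pi_i$ that runs from the endpoint of $\beta^+$ to $e$. By the table, $s_1$ runs towards $y$ and $s_2$ runs towards $x$.

The two copies of $\alpha$ have opposite boundary orientations in the cut surface. So $s_1$ and $s_2$ both agree, or both disagree, with the boundary orientation. It follows that

$$s_1\text{ and }s_2\text{ lie on opposite sides of }\beta^+.\tag{4.1}$$

In $\Pi_i$, the upper half of $e$ lies on the same side of $b$ as $s_i$. This gives (1).

**Condition (2).** Let $\omega$ be a subarc of $b$ between consecutive points of $\partial Q$. Since $z_1,z_2\in\partial Q$, it lies in the upper or lower half of $\partial N'$. By symmetry, assume it lies in the upper half. Push it vertically to an embedded subarc $\omega'$ of $s_1\cup\beta^+\cup s_2$. The interior of $\omega'$ misses $d^+$.

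Suppose $\omega$ is homotopic rel endpoints into $Q$. The top surface is $\pi_1$-injective in $N'$, so $\omega'$ and a segment of $d^+$ bound a disc in the top surface. There are three cases.

* If $\omega'$ contains neither endpoint of $\beta^+$, the disc is a bigon of $d^+$ with $\alpha$ or with $\beta^+$.
* If $\omega'$ contains one endpoint, the disc is a half-bigon.
* If $\omega'$ contains both endpoints, then by (4.1) the disc lies on both sides of its own boundary arc $\beta^+$.

All three are impossible, so (2) holds. Proposition 3.1 now says that $N'[b]$ is taut, a contradiction. ∎

## 5. Finding the deep Hopf discs on a given surface

Let $M_0$ be the JSJ piece of $M$ containing $\partial M$. Call $K$ **admissible** if $M_0$ is hyperbolic and every loop in $M\smallsetminus M_0$ has linking number zero with $K$. Hyperbolic knots are admissible.

Every incompressible torus can be isotoped off the JSJ tori. So, for admissible $K$:

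$$\text{an incompressible torus in }M\text{ on which }\operatorname{lk}(\cdot,K)\neq0\text{ is parallel to }\partial M.\tag{5.1}$$

**Theorem 5.1.** *Given an admissible knot and a minimal genus Seifert surface $S$, one can compute a finite list of crossing changes that contains, up to equivalence, the crossing change of every deep Hopf disc for $S$.*

### 5.1. The partial monodromy

Let $\mathcal D$ be a maximal system of disjoint product discs whose top edges are essential and pairwise nonisotopic. If $\mathcal D$ is empty, there are no Hopf discs, so assume it is not. Let $W\subset S$ be the union of a regular neighbourhood of $\partial S\cup d^+$ with all complementary regions that are discs.

A neighbourhood of $(\partial S\times I)\cup\mathcal D$ is a product. By irreducibility and incompressibility, this product structure extends over the added discs. We obtain $W\times I\subset N$ with top $W$. Its bottom defines a $\pi_1$-injective embedding
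$$\varphi\colon W\to S$$
that fixes $\partial S$ pointwise. The product $W\times I$ is the component of the characteristic $I$-bundle containing the suture. So $W$, $\varphi$ and $\mathcal D$ can be constructed by (A2). If $W=S$, then $K$ is fibred with monodromy $\varphi$.

Suppose a product disc in standard position meets $\mathcal D$ in $k$ arcs. By maximality, each piece of its top edge is boundary-parallel in $S$ cut along $d^+$. So its top edge is isotopic to an arc in $W$ that crosses $d^+$ at most $k$ times.

The arcs $d^+$ cut $W$ into discs and collars of the curves of $\partial W\smallsetminus\partial S$. In each piece there are finitely many systems of disjoint arcs with prescribed endpoints, since in a collar all the endpoints lie on one boundary circle. Hence

$$\text{a bound on }k\text{ confines the top edge to a computable finite set of isotopy classes.}\tag{5.2}$$

**Lemma 5.2.** *There is no cyclic sequence $u_1,\dots,u_q$ of disjoint simple closed curves in $W$, essential, nonperipheral and pairwise nonisotopic in $S$, such that each $\varphi(u_i)$ is isotopic in $S$ to $u_{i+1}$. If $W=S$, then $\varphi$ is pseudo-Anosov.*

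*Proof.* After an isotopy near their bottom curves, the annuli $u_i\times I$ would glue to a closed embedded surface in $M$. It is a torus, since $S^3$ contains no Klein bottle. Its fundamental group is generated by $u_1$ and a curve of linking number $\pm q$ with $K$. As $u_1$ has infinite order and linking number zero, the torus is incompressible.

By (5.1) it cuts off a collar of $\partial M$. The component of $S$ in this collar that contains $\partial S$ has abelian fundamental group, so it is an annulus. Then some $u_i$ is peripheral, a contradiction.

If $W=S$, this shows that $\varphi$ is irreducible. It is not periodic, since $M$ is not Seifert fibred. ∎

### 5.2. Words

Fix $2g$ disjoint arcs that cut $S$ into a disc, and a basepoint on $\partial S$ away from these arcs and from $d^\pm$. Use the dual free basis of $F=\pi_1S$, so that words are cutting sequences. Put $H=\pi_1W\le F$. We also write $\varphi\colon H\to F$ for the induced injection. For $v,w\in F$, let $(v\mid w)$ be the length of the longest common prefix of their reduced words.

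Let $\Pi$ be a Hopf disc. Isotope it, allowing its vertical sides to move, so that $\alpha$ crosses the cutting arcs minimally. Join $x$ and $y$ to the basepoint by embedded paths in $\partial S$. This closes up $\alpha$ to an element $a\in H$. The same paths close up $\alpha'$ to $\varphi(a)$, because the bottom of $N$ is $\pi_1$-injective.

The reduced word $a$ is the cutting sequence of $\alpha$ with at most $4g$ letters added at each end. Putting $\Pi$ in standard position with respect to $\mathcal D$ afterwards does not change $a$.

**Lemma 5.3.** *There is a computable constant $C$ such that every deep Hopf disc, positioned in this way, satisfies*
$$|\Pi\cap\mathcal D|\le C\Big(1+\big(a\mid\varphi(a)\big)+\big(a^{-1}\mid\varphi(a^{-1})\big)\Big).$$

*Proof.* Map the Cayley tree of $F$ equivariantly into $\tilde S$, sending vertices to lifts of the basepoint. We can compute a constant $C_0$ with two properties:

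* each edge of the tree, and each lift of an embedded path in $\partial S$, meets at most $C_0$ lifts of arcs of $d^+$ and $d^-$;
* the edges met by any one lifted arc form a set of diameter at most $C_0$.

An arc shared at $x$ gives a lifted arc that separates $\tilde x$ from the far endpoints of both $\tilde\alpha$ and $\tilde\alpha'$. Such a lift either meets one of the three boundary paths used in closing up, or meets both tree geodesics $[1,a]$ and $[1,\varphi(a)]$. In the second case it meets $[1,a]$ within distance $C_0$ of their common initial segment.

Distinct vertical arcs determine distinct lifts of $d^+$ and distinct lifts of $d^-$, since there are no bigons. So the number of arcs shared at $x$ is at most a computable multiple of $1+(a\mid\varphi(a))$. The same argument applies at $y$ with $a^{-1}$. Theorem 4.1 completes the proof. ∎

### 5.3. Bounding the common prefixes

For $n>8g$, let $\mathcal P_n$ be the set of reduced words of length $n$ that are a prefix of both $h$ and $\varphi(h)$ for some $h\in H$. For $w\in\mathcal P_n$, let $w^\flat$ be $w$ with its first and last $4g$ letters deleted.

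A *multicurve* is a nonempty disjoint union of essential, nonperipheral simple closed curves in $S$. Write $\|\mu\|$ for the geometric intersection number of a multicurve $\mu$ with the cutting arcs. Say that $\mu$ *contains* a word if the word occurs in the reduced periodic cutting sequence of some component, with either orientation.

Call $n$ **bad** if there are $w\in\mathcal P_n$ and a multicurve $\mu$ such that

* $\mu$ contains $w^\flat$; and
* in the case $W=S$, both $\|\varphi(\mu)\|\ge\|\mu\|$ and $\|\varphi^{-1}(\mu)\|\ge\|\mu\|$.

**Lemma 5.4.** *It is decidable whether a given $n$ is bad.*

*Proof.* Fix a free basis of $H$. The inclusion and $\varphi$ are injections of finitely generated free groups, so they have computable quasi-isometry and bounded cancellation constants (compare [Coo]). The first $n$ letters of $h$ and of $\varphi(h)$ in $F$ therefore depend only on a prefix of $h$, in the basis of $H$, of computable length. So $\mathcal P_n$ is computable.

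Extend the cutting arcs to an ideal triangulation of $S$, and describe multicurves by their normal coordinates. The matching conditions and the absence of peripheral components are given by linear inequalities and parity conditions. The number of strands that follow a fixed normal path is a piecewise linear function of the coordinates. When $W=S$, the maps $\varphi^{\pm1}$ act by computable piecewise linear formulas, obtained from sequences of flips.

So, for each $w$, the existence of $\mu$ is a sentence of Presburger arithmetic. Such sentences are decidable. ∎

**Lemma 5.5.** *Some $n$ is not bad.*

*Proof.* We use standard facts about laminations [CB, FLP]. Suppose every $n$ is bad, with witnesses $w_n$, $h_n$ and $\mu_n$. Pass to a subsequence so that $w_n\to\xi\in\partial F$. Then $h_n\to\xi$ and $\varphi(h_n)\to\xi$. Finitely generated subgroups of $F$ are quasiconvex, so
$$\xi\in\partial H,\qquad\varphi(\xi)=\xi .$$

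Give $S$ a hyperbolic metric with geodesic boundary. After passing to a further subsequence, the geodesic representatives of the $\mu_n$ converge in the Hausdorff topology to a lamination $\mathcal L$. It lies in the interior of $S$ by the collar lemma. Since $\mu_n$ contains $w_n^\flat$, some leaf of $\mathcal L$ has a lift ending at $\xi$. The accumulation set of the corresponding half-leaf is a nonempty lamination $\Omega\subset\mathcal L$.

Represent $\xi$ by a quasigeodesic ray $\rho$ in $W$. The leaves of $\Omega$ are the straightenings of the lines that arise as limits of longer and longer segments of $\rho$. The same holds for $\varphi(\rho)$, which also represents $\xi$. So every leaf of $\Omega$ is represented by a line in $W$ whose image under $\varphi$ represents a leaf of $\Omega$. Consequently, each minimal sublamination of $\Omega$ can be isotoped into $W$ so that its image is isotopic to a minimal sublamination of $\Omega$.

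Let $\mathcal U$ be the set of isotopy classes of the following curves:

* the closed leaves of $\Omega$;
* the nonperipheral boundary curves of the subsurfaces filled by the other minimal sublaminations of $\Omega$.

This is a finite set of pairwise disjoint classes. Each has a representative in $W$ whose image represents a member of $\mathcal U$. If $\mathcal U$ were nonempty, iterating would give a cycle forbidden by Lemma 5.2.

So $\mathcal U$ is empty, and $\Omega$ contains a minimal lamination $\Lambda$ that fills $S$. It follows that $W=S$, that $\Lambda$ is the only minimal sublamination of $\mathcal L$, and that $\varphi(\Lambda)=\Lambda$. By Lemma 5.2, $\varphi$ is pseudo-Anosov, with some dilatation $\lambda>1$. Thus $\Lambda$ is its stable or unstable lamination.

A subsequence of $\mu_n/\|\mu_n\|$ converges to a nonzero measured lamination $\nu$ supported in $\mathcal L$, and hence on $\Lambda$. Unique ergodicity gives $\varphi(\nu)=\lambda^{\pm1}\nu$. Therefore
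$$\frac{\min\big(\|\varphi(\mu_n)\|,\ \|\varphi^{-1}(\mu_n)\|\big)}{\|\mu_n\|}\longrightarrow\lambda^{-1}<1,$$
contrary to the choice of $\mu_n$. ∎

*Proof of Theorem 5.1.* By Lemmas 5.4 and 5.5, we can find an $n$ that is not bad by testing successive values.

Let $\Pi$ be a deep Hopf disc. Let $\mu(\alpha)$ consist of the two boundary curves, other than $\partial S$, of a regular neighbourhood of $\alpha\cup\partial S$. This is a multicurve, since $\alpha$ is nonseparating.

The multicurve $\mu(\alpha)$ contains the cutting sequence of $\alpha$. To see this, note that at least one of the two arcs of $\partial S$ between $x$ and $y$ meets the cutting arcs. Closing up $\alpha$ along that arc gives a cyclically reduced word, since a cancellation would contradict the minimal position of $\alpha$.

If $W=S$, flowing once around the fibration is an isotopy that returns $S$ to itself by $\varphi^{\pm1}$. It takes deep Hopf discs to deep Hopf discs with equivalent crossing changes. In this case we replace $\Pi$ by a translate that minimises $\|\mu(\alpha)\|$ over its orbit.

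Suppose that $(a\mid\varphi(a))\ge n$. The prefix $w$ of $a$ of length $n$ belongs to $\mathcal P_n$, and $w^\flat$ occurs in the cutting sequence of $\alpha$. Then $w$ and $\mu(\alpha)$ show that $n$ is bad, a contradiction. The same applies to $a^{-1}$.

Lemma 5.3 now gives $|\Pi\cap\mathcal D|\le C(2n+1)$. By (5.2), $\alpha$ belongs to a computable finite set. List both crossing changes on $c(\alpha)$ for each arc in this set. ∎

## 6. Proofs of the main theorems

We first reduce to admissible knots. That an unknotting crossing change can be moved off a companion torus is due to Scharlemann and Thompson [ST1]. We need to move the Hopf disc and the Seifert surface as well, and we deduce this from Theorem 4.1.

**Lemma 6.1.** *Let $K$ have unknotting number one and genus $g\ge2$. Then $K$ is admissible. Every unknotting crossing change is equivalent to that of a deep Hopf disc for a minimal genus Seifert surface contained in $M_0$.*

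*Proof.* The knot $K$ is prime [S1]. It is not a torus knot, since the unknotting number of a torus knot equals its genus [KM]. So $M_0$ is hyperbolic or a cable space [JS]. Put $\mathcal T=\partial M_0\smallsetminus\partial M$. In either case, a meridian of $K$ is not homotopic in $M_0$ into $\mathcal T$.

By Theorem 2.1, a given unknotting crossing change comes from a Hopf disc $\Pi$ for some minimal genus surface $S$. It is deep because $g\ge2$. Isotope $S$ to meet $\mathcal T$ minimally. Then $\mathcal D=\mathcal T\cap N$ is of the kind allowed in §4, with $d^+=d^-=\mathcal T\cap S$. Put $\Pi$ in standard position.

**The disc misses $\mathcal T$.** Otherwise, by Theorem 4.1, some arc of $\Pi\cap\mathcal D$ is shared, say at $x$. So some lift of a curve of $\mathcal T\cap S$ crosses both $\tilde\alpha$ and $\tilde\alpha'$. The lifts crossed earlier by either arc are exactly those separating this lift from $\tilde x$. Hence the first lift met by $\tilde\alpha$ is also the first met by $\tilde\alpha'$.

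The initial segments of $\alpha$ and $\alpha'$, together with a path in $\mathcal T\cap S$, therefore form a null-homotopic loop in $M_0$. The first rectangle of $\Pi$ lies in $M_0$. It is bounded by the same two segments, an arc in $\mathcal T$, and the vertical side at $x$. That side is a meridian of $K$. Combining the rectangle with the null-homotopy gives a homotopy in $M_0$ from the meridian into $\mathcal T$, a contradiction.

So $\Pi$ and $\gamma$ lie in $M_0$.

**Linking numbers vanish.** Surgery on $\gamma$ turns $M$ into a solid torus $V$. Let $E$ be the closure of a component of $M\smallsetminus M_0$. The torus $\partial E$ is incompressible in $E$ but compressible in $V$. Compressing it on the outside shows that $E$ lies in a ball in $V$.

So every loop in $E$ has intersection number zero with $\widehat S$, and hence with $S$. This excludes a cable space, on whose companion torus the linking number is nonzero. Thus $K$ is admissible.

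**The surface can be taken in $M_0$.** On each torus of $\mathcal T$, the oriented curves of intersection with $S$ now have total homology class zero. Delete $S\smallsetminus M_0$. Join the resulting boundary curves in oppositely oriented pairs, using disjoint annuli in a thin collar of $\mathcal T$.

No piece of $S$ cut along $\mathcal T$ is a disc. So the component of the new surface that contains $\partial S$ has genus at most $g$. It is therefore a minimal genus Seifert surface in $M_0$. The disc $\Pi$ is still a Hopf disc. The curve $\gamma$ and its framing are unchanged, so the crossing change is the same. ∎

*Proof of Theorems A and B.* Compute the genus $g$ by (A1). If $g=0$, the unknotting number is zero.

Suppose $g=1$. Then $K$ has unknotting number one if and only if it is a doubled knot [ST2, Corollary 3.2], [Ko]. This is decidable as follows. If $K$ is a double, its companion is either the unknot or a knot with exterior $\overline{M\smallsetminus M_0}$. In the second case the companion is determined up to mirror image [GL1], and can be found by (A1) and an enumeration of diagrams. The Alexander polynomial determines the twisting up to sign. This leaves finitely many doubled knots to compare with $K$. The unknotting crossing changes of a doubled knot are given explicitly in [CL, Theorems 1.1 and 1.2]: there are two for the figure-eight knot and one otherwise.

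Suppose $g\ge2$, and proceed as follows.

1. Construct $M_0$ by (A2) and test whether $K$ is admissible. If it is not, Lemma 6.1 shows that no crossing change unknots $K$.
2. List the genus $g$ Seifert surfaces in $M_0$ by (A3).
3. For each surface, compute the finite list of crossing changes given by Theorem 5.1.
4. Perform each listed crossing change, and keep those that give the unknot.

By Lemma 6.1, the final list contains every unknotting crossing change up to equivalence. The knot has unknotting number one exactly when this list is nonempty. ∎

*Proof of Theorem C.* A hyperbolic knot is admissible, with $M_0=M$. By Theorem 2.1, every crossing change that lowers its genus by at least two comes from a deep Hopf disc. Carry out steps 2 and 3 above. Then use (A1) to keep the crossing changes that lower the genus by at least two. ∎
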